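# Circuit lower bounds from Frege and Extended Frege lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $\oplus\mathsf P\subseteq\mathsf{P/poly}$, then Extended Frege (EF) becomes polynomially bounded when it is given *any* exponential circuit lower bound as an axiom. Hence, if EF efficiently proves one such lower bound, every superpolynomial EF lower bound implies $\oplus\mathsf P\not\subseteq\mathsf{P/poly}$. A connection of this kind was known for Implicit EF, and Arteche, Khaniki, Pich and Santhanam asked whether it holds for EF. Under the same single hypothesis, an EF lower bound for graph or tensor non-isomorphism implies $\mathsf P\ne\mathsf{NP}$. We also prove analogous theorems for Frege and $\mathsf{NC}^1$.

## 1. Introduction

Does a superpolynomial lower bound for Frege or EF imply a Boolean circuit lower bound? The best previous results we know are the following; see [KPS] for a recent discussion.

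- Grochow and Pitassi [GP] showed that lower bounds for the Ideal Proof System imply the algebraic separation $\mathsf{VP}\ne\mathsf{VNP}$. EF lower bounds do too, if EF efficiently proves their axioms for polynomial identity testing.
- Pich and Santhanam [PS] derived $\mathsf P\neq\mathsf{NP}$ from EF lower bounds under two hypotheses. Their Condition I says that $\mathsf S^1_2$ proves an exponential average-case circuit lower bound for a function in $\mathsf E$. The second hypothesis is a provable reduction that is not known to exist, such as one from learning to the inversion of one-way functions. Variants instead assume provable witnessing functions or anticheckers for SAT.
- Arteche, Khaniki, Pich and Santhanam [AKPS] removed the second hypothesis by passing to *Implicit* EF, whose proofs are succinct descriptions of exponentially long EF proofs. Lower bounds for Implicit EF with average-case circuit lower bound axioms imply $\#\mathsf P\not\subseteq\mathsf{FP/poly}$. They asked whether Implicit EF can be replaced by the quantified system $\mathsf G$, "or even by Extended Frege".

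We answer this question positively, with a weaker axiom and a stronger conclusion. We also obtain the connection for Frege, and lower bounds for $\mathsf{NP}$ and $\mathsf P$ from natural families of tautologies.

### Results

For $h:\{0,1\}^\ell\to\{0,1\}$ we use three propositional formulas, each of size $\mathrm{poly}(2^\ell,s)$:

- $\mathrm{tt}(h,s)$: no circuit of size at most $s$ computes $h$.
- $\mathrm{avg}(h,s)$: every circuit of size at most $s$ agrees with $h$ on less than a $1/2+1/s$ fraction of inputs.
- $\mathrm{favg}(h,s)$: the same statement for formulas of depth at most $\log s$.

Fix $\varepsilon>0$ and an arbitrary sequence $\mathbf h=(h_\ell)_{\ell\ge \ell_0}$, where $h_\ell$ has $\ell$ inputs. Let $\mathrm{EF}_{\mathbf h}$ be EF with all substitution instances of the formulas $\mathrm{tt}(h_\ell,\lfloor2^{\varepsilon\ell}\rfloor)$ as axioms. Let $\mathrm F_{\mathbf h}$ be Frege with all substitution instances of the formulas $\mathrm{favg}(h_\ell,\lfloor2^{\varepsilon\ell}\rfloor)$ as axioms.

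For $\varepsilon<1/3$ and random $\mathbf h$, both systems are almost surely sound for some $\ell_0$. If $\mathbf h\in\mathsf E$ has the stated hardness, they are Cook–Reckhow systems. Throughout, $\mathsf{NC}^1$ is nonuniform.

**Theorem 1.** *The following hold for every $\varepsilon$ and $\mathbf h$.*

*(a) If $\mathrm{EF}_{\mathbf h}$ is not polynomially bounded, then $\oplus\mathsf P\not\subseteq\mathsf{P/poly}$. In particular, $\#\mathsf P\not\subseteq\mathsf{FP/poly}$.*

*(b) If the graph or tensor non-isomorphism tautologies (Section 6) have no polynomial-size $\mathrm{EF}_{\mathbf h}$ proofs, then $\mathsf{NP}\not\subseteq\mathsf{P/poly}$.*

*(c) If $\mathrm F_{\mathbf h}$ is not polynomially bounded, then $\oplus\mathsf P\not\subseteq\mathsf{NC}^1$.*

*(d) If the matrix tautologies $AB=I\to BA=I$ over $\mathbb F_2$ have no polynomial-size $\mathrm F_{\mathbf h}$ proofs, then the determinant over $\mathbb F_2$ has no polynomial-size Boolean formulas. In particular, $\mathsf P\not\subseteq\mathsf{NC}^1$.*

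The tautologies in (d) are a standard candidate for separating Frege from EF [SC, HT]. Tensor non-isomorphism was studied for algebraic proof systems in [GGPS].

Let **LB** be the statement that, for some $\varepsilon>0$ and some $\mathbf h$, the formulas $\mathrm{tt}(h_\ell,\lfloor 2^{\varepsilon\ell}\rfloor)$ have EF proofs of size $2^{O(\ell)}$. Neither the functions nor the proofs need to be uniform. Condition I of [PS] implies LB.

**Corollary 2.** *If LB holds, then (a) and (b) hold for EF itself. If Frege has polynomial-size proofs of the axioms of some $\mathrm F_{\mathbf h}$, then (c) and (d) hold for Frege itself.*

Krajíček and Razborov conjecture that EF cannot efficiently prove any superpolynomial circuit lower bound (see [GGLST]). This would make LB false. With no provability hypothesis, we show that an exponential EF lower bound must establish either their conjecture or a circuit lower bound for $\oplus\mathsf P$.

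**Corollary 3.** *Suppose that for some $\delta>0$ and all large $m$, some tautology of size at most $m$ has no EF proof of size $2^{m^\delta}$. Then at least one of the following holds.*

1. *$\oplus\mathsf P\not\subseteq\mathsf{P/poly}$.*
2. *There is $k$ such that for all large $\ell$, all $h:\{0,1\}^\ell\to\{0,1\}$ and all $s\ge\ell^k$, the formula $\mathrm{tt}(h,s)$ has no EF proof of size $2^{\ell^2}$.*

### What is not proved

We do not show that an arbitrary EF lower bound implies $\mathsf P\ne\mathsf{NP}$. Two gaps remain.

The first is the hypothesis LB, which for (a) is the weakest possible. Indeed, LB holds if EF is polynomially bounded. So, by Corollary 2, the implication

$$\text{EF is not polynomially bounded}\ \Longrightarrow\ \oplus\mathsf P\not\subseteq\mathsf{P/poly}$$

is *equivalent* to "LB or $\oplus\mathsf P\not\subseteq\mathsf{P/poly}$". Proving it outright would give $\mathsf{NEXP}\not\subseteq\mathsf{P/poly}$ [PS, AKPS].

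The second is the class $\oplus\mathsf P$ in (a). Replacing it by $\mathsf{NP}$ would show that $\mathsf{NP}\subseteq\mathsf{P/poly}$ implies $\mathsf{coNP}\subseteq\mathsf{AM}$, since Arthur can send random truth tables. The known Karp–Lipton collapses do not give this [HV].

### The idea

The soundness proof for sum-check used in [AKPS] compares the prover's answers with true exponential sums, which EF has no apparent way to define. Our propositional proofs never mention such sums.

We take a Boolean circuit that supposedly computes a Nullstellensatz certificate for $\varphi$, and test it on lines. A falsifying assignment $a$ forces a test to fail in *every* plane through $a$. The relevant lines are translates of lines that do not depend on $a$. A circuit lower bound lets the proof system show that the Nisan–Wigderson generator is almost invariant under translations. It therefore suffices to run the tests on the generator's outputs.

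## 2. Conventions

Logarithms are binary and circuits have fan-in two. The letter $c$ denotes a sufficiently large absolute constant, which may differ between statements. Size bounds $S$ are at least 2. For $h$ with $\ell$ inputs, put

$$\rho=\rho(\ell,s)=\max(1,\ell/\log s).$$

In Theorem 1, $\rho=O(1)$. We write $P+\Gamma$ for the system $P$ with all substitution instances of $\Gamma$ as axioms. In EF, the gates of circuits are named by extension variables.

We use the following standard facts; see [Kra].

**Evaluation and substitution.** EF can evaluate a circuit on constant inputs with a polynomial-size proof. It also proves in polynomial size that copies of a circuit with equal inputs have equal outputs. Frege does the same for formulas. In both systems, a derivation of a formula gives derivations of its substitution instances with polynomial overhead.

**Counting.** Frege has polynomial-size formulas for the number and the parity of true formulas in a list. It has polynomial-size proofs of the rules for splitting and reordering sums and for adding inequalities [Bus]. Every probability inside a propositional proof below is such an explicit count.

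**Small fields.** Let $\mathbb F$ have characteristic 2 and $q$ elements. Represent its elements in an $\mathbb F_2$-basis containing 1. Addition is bitwise XOR, and multiplication is a table lookup of depth $O(\log q)$. The ring laws have Frege proofs of size $\mathrm{poly}(q)$ by case analysis. So Frege can expand and rearrange products of a constant number of sums in polynomial size. With $0^0=1$, it verifies by evaluation that

$$\sum_{\lambda\in\mathbb F}\lambda^j=0\qquad(0\le j\le q-2).\tag{1}$$

**Cook's translation** [Coo]. If $\mathsf{PV}_1$ proves a universal statement about polynomial-time functions, its propositional translations have polynomial-size EF proofs. We use this only in Section 7.

**Using the axioms.** We use the usual encodings of $\mathrm{tt}$ and $\mathrm{avg}$, as in [PS]. Their variables describe a circuit and the values of its gates on all inputs. The variables of $\mathrm{favg}$ label a complete binary tree of depth $\lfloor\log s\rfloor$, with $\wedge,\vee$ at internal nodes and literals or constants at leaves.

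Let $E(a,x)$ be a circuit of size at most $s$, counting one gate for each parameter $a_i$ that it reads. Describe $a_i$ as a constant gate with value $a_i$, and substitute this description into $\mathrm{avg}(h,s)$. This gives a derivation of size $\mathrm{poly}(2^\ell,s)$ of

$$\Pr_x[E(a,x)=h(x)]<\tfrac12+\tfrac1s,\tag{2}$$

with $a$ free. The same works in $\mathrm{Frege}+\mathrm{favg}(h,s)$ if $E$ has depth at most $\log s$.

## 3. Provable invariance of the Nisan–Wigderson generator

**Lemma 4** (designs [NW]). *Let $\ell,k\ge1$, $M\le2^k$ and $\sigma=\ell\lceil6\ell/k\rceil$. There are $\ell$-element sets $I_1,\dots,I_M\subseteq[\sigma]$ whose pairwise intersections have size at most $k$.*

*Proof.* Split $[\sigma]$ into $\ell$ equal blocks. A random transversal meets a fixed transversal in at least $k$ points with probability at most $\binom{\ell}{k}(k/6\ell)^k<2^{-k}$. So the sets can be chosen one at a time. ∎

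Given $h$, $s$ and $M$, take such a design with $k=\lfloor(\log s)/4\rfloor$, and define

$$G(z)=\big(h(z|_{I_1}),\dots,h(z|_{I_M})\big).$$

There are $2^\sigma=s^{O(\rho^2)}$ seeds $z$. For a circuit $D(a,r)$ with $r\in\{0,1\}^M$, write

$$\langle D\rangle=2^{-\sigma}\sum_z D(a,G(z)).$$

The strings $G(z)$ are constants, and $a$ consists of free variables.

A **shear** is a map $\theta(r)=r\oplus\tau(a,r)$ such that, for some $J\subseteq[M]$, the circuit $\tau$ outputs zero outside $J$ and reads no $r_i$ with $i\in J$. Translations $r\mapsto r\oplus\tau(a)$ are shears.

**Lemma 5.** *Let $D$ and $\tau$ have size at most $S$, let $M\le S$, and let $s\ge S^c$. Then $\mathrm{EF}+\mathrm{avg}(h,s)$ proves*

$$\langle D\circ\theta\rangle\ge\langle D\rangle-2M/s$$

*in size $s^{O(\rho^2)}$. If $D$ and $\tau$ have depth at most $\log S$, so does $\mathrm{Frege}+\mathrm{favg}(h,s)$.*

*Proof.* Let $\theta_i$ add only the first $i$ bits of $\tau$. Thus $\theta_0$ is the identity and $\theta_M=\theta$. It suffices to derive, for each $i\in J$,

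$$\langle D\circ\theta_{i-1}\rangle-\langle D\circ\theta_i\rangle\le2/s.\tag{3}$$

Fix the seed bits outside $I_i$, and write $x=z|_{I_i}$. For $b\in\{0,1\}$, let $r^b(x)$ be $G(z)$ with its $i$-th bit replaced by $b$. Each bit of $r^b(x)$ depends on at most $k$ bits of $x$. It therefore has a formula of size $O(2^k)$ and depth $2k+O(1)$. Define

$$D_b(a,x)=\tau_i(a,r^b(x))\wedge D\big(a,\theta_{i-1}(r^b(x))\big).$$

These circuits and their negations have size $O(S2^k)\le s$. In the Frege case their depth is at most $2k+2\log S+O(1)\le\log s$.

Since $\tau$ does not read $r_i$, considering the two values of $\tau_i$ gives

$$D(a,\theta_{i-1}(G(z)))-D(a,\theta_i(G(z)))=D_{h(x)}(a,x)-D_{1-h(x)}(a,x).$$

For either value of $h(x)$, the right side equals

$$[D_1(a,x)=h(x)]+[\neg D_0(a,x)=h(x)]-1.$$

For each constant $x$, these identities follow by evaluating the tables and comparing copies of $D$ and $\tau$.

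By (2), applied to $D_1$ and $\neg D_0$, the last expression has average less than $2/s$ over $x$. Summing over all fixings of the other seed bits gives (3). The derivation has size $\mathrm{poly}(2^\sigma,s)$. ∎

Jeřábek [Jer1] formalized the Nisan–Wigderson generator in bounded arithmetic. Lemma 5 never compares the generator with the uniform distribution. It therefore needs no approximate counting, and it works in Frege.

## 4. Using a certificate without proving it correct

**Definition 6.** A *certificate of size $S$* for a formula $\varphi(a_1,\dots,a_n)$ consists of:

1. A field $\mathbb F$ of characteristic 2 with $q\le S$ elements, and an integer $d\ge1$ with $3d\le q-2$.
2. A system $\mathcal E$ of at most $S$ polynomial equations over $\mathbb F_2$, each of degree at most 3, in variables $X_1,\dots,X_n,Y_1,\dots,Y_{n'}$, where $n+n'\le S$.
3. A Frege proof of size at most $S$ of: "if $a\in\{0,1\}^n$ and $b\in\mathbb F^{n'}$ satisfy $\mathcal E$, then $\varphi(a)$".
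4. A Boolean circuit of size at most $S$ computing a polynomial map $W:\mathbb F^n\to\mathbb F^{n'}$ of total degree at most $d$, such that $(x,W(x))$ satisfies $\mathcal E$ for every $x\in\mathbb F^n$.

The certificate is *shallow* if this circuit has depth at most $\log S$.

The properties in item 4 need only be true. No proof of them is supplied.

**Proposition 7.** *Suppose $\varphi$ has a certificate of size $S$ and $s\ge S^c$. Then, for every $h$, the system $\mathrm{EF}+\mathrm{avg}(h,s)$ proves $\varphi$ in size $s^{O(\rho^2)}$. If the certificate is shallow, so does $\mathrm{Frege}+\mathrm{favg}(h,s)$.*

*Proof.* **The test.** For $x,w\in\mathbb F^n$, the circuit $\mathrm{Line}(x,w)$ computes $W(x+\lambda w)$ for all $\lambda\in\mathbb F$. From $d+1$ of these values it interpolates vectors $c_0,\dots,c_d$. It accepts if $(x,W(x))$ satisfies $\mathcal E$ and

$$W(x+\lambda w)=\sum_{j\le d}c_j\lambda^j\quad\text{for all }\lambda\in\mathbb F.$$

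Define a circuit on $M=2n\log q$ bits by

$$D(y,u)=\bigwedge_{\mu\ne0}\big(\mathrm{Line}(\mu y,u)\wedge\mathrm{Line}(\mu u,y)\big).$$

It has size $\mathrm{poly}(S)$. Interpolation is a fixed $\mathbb F_2$-linear map, so $D$ has depth $O(\log S)$ if the certificate is shallow.

By item 4, $D$ accepts every input. In particular it accepts every $G(z)$. Hence the variable-free statement $\langle D\rangle=1$ has a proof by evaluation.

Let $\Theta$ be the following list of $2(q-1)$ translations, with $a$ as a parameter:

$$(y,u)\mapsto(y+\mu^{-1}a,\,u),\qquad(y,u)\mapsto(y,\,u+\mu^{-1}a)\qquad(\mu\ne0).$$

**The plane argument.** For any constants $y,u$, we prove the following in size $\mathrm{poly}(S)$, without additional axioms:

$$\bigwedge_{\theta\in\Theta}D(\theta(y,u))\ \to\ \varphi(a).\tag{4}$$

The argument adapts the row-and-column argument of low-degree testing [RS].

Assume the antecedent. Its conjuncts give $\mathrm{Line}(a+\mu u,y)$ for all $\mu\ne0$, and $\mathrm{Line}(a+\lambda y,u)$ for all $\lambda\ne0$. Put $W_{\lambda,\mu}=W(a+\lambda y+\mu u)$. Using the coefficients computed by these tests, we obtain:

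- (i) $W_{\lambda,\mu}=\sum_{j\le d}c_{\mu,j}\lambda^j$ for all $\mu\ne0$ and all $\lambda$.
- (ii) $W_{\lambda,\mu}=\sum_{j\le d}c'_{\lambda,j}\mu^j$ for all $\lambda\ne0$ and all $\mu$.
- (iii) $(a+\lambda y,W_{\lambda,0})$ satisfies $\mathcal E$ for all $\lambda\ne0$.

Define

$$B(\lambda)=\sum_{j\le d}\Big(\sum_{\mu\ne0}c_{\mu,j}\Big)\lambda^j.$$

By (i), $B(\lambda)=\sum_{\mu\ne0}W_{\lambda,\mu}$. For $\lambda\ne0$, (ii) and (1) give $\sum_{\mu\in\mathbb F}W_{\lambda,\mu}=0$. Since the characteristic is 2, it follows that $B(\lambda)=W_{\lambda,0}$ for $\lambda\neq0$.

Let $p=0$ be an equation of $\mathcal E$. By (iii), $p(a+\lambda y,B(\lambda))=0$ for all $\lambda\ne0$. Each monomial of $p$ has at most three factors. Expanding therefore writes $p(a+\lambda y,B(\lambda))$ as a sum of $\mathrm{poly}(S)$ terms, each of degree at most $3d\le q-2$ in $\lambda$. By (1), its sum over all $\lambda\in\mathbb F$ is zero. Hence $p(a,B(0))=0$ too.

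So $(a,B(0))$ satisfies $\mathcal E$. Substituting $B(0)$ for $b$ in item 3 gives $\varphi(a)$, which proves (4).

We used only the small-field rules and the equality of copies of $W$ on equal inputs. For a shallow certificate, this is a Frege proof.

**Counting.** Lemma 5 and $\langle D\rangle=1$ give

$$\sum_{\theta\in\Theta}\big(1-\langle D\circ\theta\rangle\big)\le 4qM/s<1.$$

Suppose $\neg\varphi(a)$. By (4), for each seed $z$ at least one of the values $D(\theta(G(z)))$ is zero. Averaging over $z$ shows that the same sum is at least 1. This contradiction derives $\varphi(a)$, in total size $s^{O(\rho^2)}$. ∎

## 5. Constructing certificates

Apart from item 3 of Definition 6, nothing in this section has to be formalized.

**Lemma 8.** *If $\oplus\mathsf P\subseteq\mathsf{P/poly}$, every tautology of size $m$ has a certificate of size $m^{O(1)}$. If $\oplus\mathsf P\subseteq\mathsf{NC}^1$, it has a shallow certificate of size $m^{O(1)}$.*

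*Proof.* We use the usual certificate that a polynomial vanishes on a cube; compare [BS, GP]. Let $d=m$, and let $q$ be the least power of 2 with $q\ge3m+2$.

Introduce a variable $Y_\psi$ for each subformula $\psi$ of $\varphi$, and further variables $Y_1,\dots,Y_n$. The system $\mathcal E$ sets each leaf variable equal to the corresponding $X_i$ or constant. It also contains the gate equations

$$Y_{\neg\psi}=1+Y_\psi,\qquad Y_{\psi\wedge\chi}=Y_\psi Y_\chi,\qquad Y_{\psi\vee\chi}=Y_\psi+Y_\chi+Y_\psi Y_\chi,$$

and the equation

$$1+Y_\varphi=\sum_{i=1}^n(X_i^2+X_i)Y_i.$$

For Boolean $X=a$, Frege proves $Y_\psi=\psi(a)$ one subformula at a time. The last equation then gives $\varphi(a)$. This is item 3.

The leaf and gate equations define polynomials $P_\psi(X)$ of degree at most $m$. Let $P_0=1+P_\varphi$. Obtain $P_i$ from $P_{i-1}$ by replacing every positive power of $X_i$ by $X_i$. Then

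$$P_{i-1}+P_i=(X_i^2+X_i)Q_i$$

for a polynomial $Q_i$ of degree at most $m$. Multilinear interpolation gives

$$P_i(x)=\sum_{b\in\{0,1\}^i}P_0(b,x_{i+1},\dots,x_n)\prod_{j\le i}(1+x_j+b_j).\tag{5}$$

Since $\varphi$ is a tautology, $P_n=0$. Telescoping shows that $W=((P_\psi)_\psi,Q_1,\dots,Q_n)$ satisfies $\mathcal E$ identically.

It remains to compute $W$. By (5), each bit of $P_i(x)$ is the parity, over $b$, of a bit computable in polynomial time from $\varphi,i,x,b$ and the tables of $\mathbb F$. So one language in $\oplus\mathsf P$ gives all bits of all $P_i(x)$ and $P_\psi(x)$.

To compute $Q_i(x)$, fix $m+1$ elements of $\mathbb F\setminus\{0,1\}$. Substitute each of them for $x_i$ in $(P_{i-1}+P_i)/(x_i^2+x_i)$, and interpolate in this coordinate.

Thus $W$ is computed by $\mathrm{poly}(m)$ parallel $\oplus\mathsf P$ queries, followed by a circuit of polynomial size and depth $O(\log m)$. Both claims follow. ∎

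**Lemma 9.** *If the determinant over $\mathbb F_2$ has polynomial-size Boolean formulas, then the $n\times n$ tautology $AB=I\to BA=I$ has a shallow certificate of size $n^{O(1)}$.*

*Proof.* Put $C=AB$ and $\Delta=C+I$. Let $\mathcal E$ consist of the equations

$$(BA+I)_{kl}=\sum_{i,j}Y^{kl}_{ij}\Delta_{ij}.$$

They have degree 3, and item 3 is immediate.

Let $C_i$ have the first $i$ rows of $C$ and the remaining rows of $I$. Expanding along row $i$ and telescoping gives

$$1+\det C=\sum_{i,j}\Delta_{ij}\operatorname{cof}_{ij}(C_i).$$

Multiplying $A(BA+I)=\Delta A$ on the left by $\det(B)\operatorname{adj}(A)$ gives

$$\det(C)(BA+I)=\det(B)\operatorname{adj}(A)\,\Delta A.$$

Hence $\mathcal E$ is solved by the polynomials

$$W^{kl}_{ij}=\operatorname{cof}_{ij}(C_i)\,(BA+I)_{kl}+\det(B)\operatorname{adj}(A)_{ki}A_{jl}.$$

They have degree at most $d=2n$. Let $q$ be the least power of 2 with $q\ge 3d+2$. It suffices to compute determinants over $\mathbb F$ in depth $O(\log n)$.

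The determinant is an entry of a product of polynomially many polynomial-size matrices, whose entries are affine forms in the input [MV]. Replace each field element by its multiplication matrix over $\mathbb F_2$. Each bit of the determinant becomes an entry of an iterated matrix product over $\mathbb F_2$.

Such an entry is an entry of the inverse of a block unitriangular matrix, and hence a minor of that matrix. So each bit is an $\mathbb F_2$-determinant whose entries are affine functions of the input bits. The hypothesis and formula balancing give depth $O(\log n)$. ∎

## 6. Non-isomorphism tautologies

By a *tensor* we mean a pair $T\in(\mathbb F_2^n)^{\otimes3}\times(\mathbb F_2^n)^{\otimes2}$. An $n\times n$ matrix $A$ acts on it by $(A^{\otimes3},A^{\otimes2})$. Two tensors are isomorphic if an invertible matrix maps one to the other. This relation is in $\mathsf{NP}$. When the second components are zero, it is equivalence of trilinear forms.

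For non-isomorphic $T,T'$, the *tensor non-isomorphism tautology*, in matrix variables $A,B$, is

$$\mathrm{NonIso}(T,T'):\qquad\neg(BA=I\ \wedge\ A\cdot T=T').$$

For non-isomorphic graphs $H,H'$ on $[n]$, the *graph non-isomorphism tautology* says that $A$ is not the permutation matrix of an isomorphism from $H$ to $H'$.

The graph case reduces to the tensor case. Let $T_H$ consist of $\sum_i e_i^{\otimes3}$ and the adjacency matrix of $H$. Suppose an invertible $A$ fixes $\sum_i e_i^{\otimes3}$. Contracting with $e_j$ gives

$$A\operatorname{diag}(A^{\mathsf T}e_j)A^{\mathsf T}=e_je_j^{\mathsf T}.$$

Comparing ranks shows that each row of $A$ has exactly one 1, so $A$ is a permutation matrix. Thus non-isomorphic graphs give non-isomorphic tensors.

Conversely, from the assumption that $A$ is a graph isomorphism, Frege derives $A^{\mathsf T}A=I$ and $A\cdot T_H=T_{H'}$ in polynomial size. Each entry needs a case analysis on the images or preimages of at most three vertices. So the graph tautology follows from the instance $B=A^{\mathsf T}$ of $\mathrm{NonIso}(T_H,T_{H'})$.

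**Proposition 10.** *Suppose a circuit $C$ of size at most $S$, where $S\ge n$, accepts every tensor isomorphic to $T$ and rejects every tensor isomorphic to $T'$. If $s\ge S^c$, then for every $h$ the system $\mathrm{EF}+\mathrm{avg}(h,s)$ proves $\mathrm{NonIso}(T,T')$ in size $s^{O(\rho^2)}$.*

*Proof.* The argument is a propositional version of the non-isomorphism protocol of [GMW]. We may assume that $\mathrm{avg}(h,s)$ is a tautology. Otherwise it has a false variable-free instance, from which everything follows.

Let $M=2n^2$, and view $r\in\{0,1\}^M$ as a pair of matrices $(U,V)$. The circuit $D(U,V)$ computes a candidate inverse $V^*$ of $V$ by Gaussian elimination. It accepts if $VV^*=I$ and $C(V\cdot T)=1$. It accepts whenever $V$ is invertible, and so it accepts more than a quarter of all inputs.

Since the axiom is a tautology, the conclusion of Lemma 5 is true. Apply it to $\neg D$ and each constant translation, and average over all translations. This averaging takes place outside the proof system. It shows that

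$$\langle D\rangle\ge\tfrac14-2M/s.$$

This is a true variable-free statement, so EF proves it by evaluation.

Consider the two shears

$$\theta_1(U,V)=(U+VB,\,V),\qquad\theta_2(U,V)=(U,\,V+UA).$$

Two applications of Lemma 5 derive

$$\langle D\circ\theta_2\circ\theta_1\rangle\ge\tfrac14-6M/s>0.\tag{6}$$

Now argue in EF from $BA=I$ and $A\cdot T=T'$. For each constant pair $(U,V)=G(z)$, the second component of $\theta_2(\theta_1(U,V))$ is

$$V+UA+VBA=UA.$$

There are two cases.

- If $U$ is invertible, expanding the sums gives $(UA)\cdot T=U\cdot(A\cdot T)=U\cdot T'$. This is a constant tensor on which $C$ evaluates to 0.
- If $U$ is singular, take a constant row vector $v\ne0$ with $vU=0$. Then $v(UA)(UA)^*=0$, so $(UA)(UA)^*\ne I$.

In both cases EF proves that $D$ rejects. Hence $\langle D\circ\theta_2\circ\theta_1\rangle=0$, contradicting (6). ∎

## 7. Worst-case axioms suffice for EF

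Hardness amplification was formalized in bounded arithmetic by Jeřábek [Jer2]. We give a self-contained version with the parameters we need. Its ingredients are low-degree extension, hard-core sets and a derandomized XOR lemma [BFNW, Imp, IW].

**Lemma 11.** *Let $h$ have $\ell\ge1$ inputs, let $t\ge\max(\ell,3)$, and let $s\ge t^c$. There is a function $g$ with $\ell'=O(\rho(\ell,t)^2\log t)$ inputs such that $\mathrm{EF}+\mathrm{tt}(h,s)$ proves $\mathrm{avg}(g,t)$ in size $\mathrm{poly}(2^{\ell'},s)$.*

*Proof.* **Construction.** Put $b=\lceil\log t\rceil$ and $e=\max(3,\lceil\ell/b\rceil)\le t$. Let $\mathbb F$ have $q=2^{2b+1}$ elements, so that $2t^2\le q<8t^2$.

Map $x\in\{0,1\}^\ell$ to $\iota(x)\in\mathbb F^e$ by cutting it into $b$-bit blocks and padding with zeros. Interpolate a polynomial $\hat h$, of degree less than $2^b$ in each variable, with $\hat h(\iota(x))=h(x)$. Its total degree is at most $2^{2b}\le q-2$.

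Let $\pi:\mathbb F\to\mathbb F_2$ be $\mathbb F_2$-linear with $\pi(1)=1$, and put $f(v)=(-1)^{\pi(\hat h(v))}$. By (1),

$$(-1)^{h(x)}=\prod_{\lambda\ne0}f(\iota(x)+\lambda y)\qquad\text{for all }x\text{ and all }y\in\mathbb F^e.\tag{7}$$

Set

$$\nu=e\log q,\qquad\delta=\frac1{6q},\qquad K=\frac{6t}{\delta},\qquad\gamma=\frac1{2tK}.$$

Then $K=36tq\le q^3\le2^\nu$. Identify $\mathbb F^e$ with $\{0,1\}^\nu$ and with the field of $2^\nu$ elements. Choose distinct elements $\omega_1,\dots,\omega_K$ of that field.

By Lemma 4, take $\nu$-element sets $I_1,\dots,I_K\subseteq[\sigma]$ with pairwise intersections of size at most $\lceil\log K\rceil$. For $z\in\{0,1\}^\sigma$ and $\alpha,\beta\in\{0,1\}^\nu$, define

$$v_j=z|_{I_j}+\alpha\omega_j+\beta,\qquad(-1)^{g(z,\alpha,\beta)}=\prod_{j=1}^Kf(v_j).$$

On a uniform input, the $v_j$ are uniform and pairwise independent. The input length $\ell'=\sigma+2\nu$ is as claimed.

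Suppose a circuit $C$ of size at most $t$ violates $\mathrm{avg}(g,t)$. Viewing $C$ as $\pm1$-valued, we have $\mathbb E[C\prod_jf(v_j)]\ge2/t$. We construct a circuit for $h$ in three steps.

**Step 1: a weak predictor.** Let $w:\{0,1\}^\nu\to[0,1]$ have mean at least $\delta$, and let its values be multiples of $\gamma^2$. We find a function $R:\{0,1\}^\nu\to[-1,1]$, whose values are multiples of $\gamma$ and whose circuit size is $t^{O(1)}$, such that

$$\mathbb E_v[w(v)f(v)R(v)]\ge\gamma.\tag{8}$$

Put $f'=(1-w)f$ and $X=\sum_jw(v_j)$. The mean $\mu$ of $X$ is at least $6t$, and its variance is at most $\mu$. Using $\prod_j(1-w(v_j))\le1/(1+X)$ and Chebyshev's inequality,

$$\Big|\mathbb E\Big[C\prod_jf'(v_j)\Big]\Big|\le\Pr[X<\mu/2]+\frac2\mu\le\frac6\mu\le\frac1t.$$

We also have the telescoping identity

$$\prod_jf(v_j)-\prod_jf'(v_j)=\sum_jw(v_j)f(v_j)\prod_{i<j}f'(v_i)\prod_{i>j}f(v_i).$$

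So for some $j$, the $j$-th summand times $C$ has expectation at least $1/(tK)=2\gamma$. By exhaustive search, find this $j$ and a fixing of $\alpha$, $\beta$ and the bits of $z$ outside $I_j$ that preserves the bound.

Now $v=v_j$ is uniform and determines the entire input. Let $R(v)$ be

$$C\cdot\prod_{i<j}f'(v_i)\prod_{i>j}f(v_i),$$

rounded towards zero to a multiple of $\gamma$. Rounding loses at most $\gamma$, so (8) holds. Each factor other than $C$ depends on at most $\lceil\log K\rceil$ bits of $v$, so it is a table with at most $2K$ entries. Hence $R$ has size $t^{O(1)}$, regardless of the complexity of $w$.

**Step 2: boosting.** Start with the function $\Phi=0$. Given $\Phi$, let

$$w=\min(1,\max(0,1-f\Phi)).$$

While $\mathbb E w\ge\delta$, obtain $R$ from Step 1 and replace $\Phi$ by $\Phi+\gamma R$. All values of $\Phi$ and $w$ remain multiples of $\gamma^2$.

Let $\psi(u)$ be $0$ for $u\le0$, $u^2/2$ for $0\le u\le1$, and $u-1/2$ for $u\ge1$. Then $w=\psi'(1-f\Phi)$, and

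$$\psi(u-\eta)\le\psi(u)-\eta\psi'(u)+\eta^2/2.$$

The nonnegative potential $\mathbb E\,\psi(1-f\Phi)$ starts at $1/2$. By (8), it drops by at least $\gamma^2/2$ in each round. So there are at most $\gamma^{-2}$ rounds.

At the end, $\tilde f=\operatorname{sign}\Phi$ has size $t^{O(1)}$, where $\operatorname{sign}0=1$. It differs from $f$ only where $w=1$, and hence on less than a $\delta$ fraction of points.

**Step 3: correcting all errors.** Call $y$ *bad for $x$* if $\tilde f\ne f$ at some point $\iota(x)+\lambda y$ with $\lambda\ne0$. For each $x$, at most a $q\delta=1/6$ fraction of the $y$ are bad.

Choose $y_1,\dots,y_{3\ell}$ one at a time, each minimizing $\sum_x4^{N_x}$, where $N_x$ counts the chosen directions that are bad for $x$. By averaging, each choice multiplies this sum by at most $3/2$. The final sum is at most

$$2^\ell(3/2)^{3\ell}<4^{3\ell/2}.$$

So $N_x<3\ell/2$ for every $x$. By (7), the majority over $i$ of $\prod_{\lambda\ne0}\tilde f(\iota(x)+\lambda y_i)$ equals $(-1)^{h(x)}$ for every $x$. This gives a circuit for $h$ of size at most $t^c$.

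**Formalization.** Steps 1–3 form a deterministic algorithm that runs in time $\mathrm{poly}(2^{\ell'})$. Its input is $C$, the parameters, the design, and the tables of $h,f,g$ and the two fields.

Take the following properties of these data as hypotheses:

- the stated parameter values and the design bounds;
- identity (7) and the definition of $g$;
- uniformity and pairwise independence of the $v_j$;
- bijectivity of the maps $y\mapsto\iota(x)+\lambda y$ for $\lambda\ne0$.

Each can be checked in time $\mathrm{poly}(2^{\ell'})$.

Every expectation above is a sum of $\mathrm{poly}(2^{\ell'})$ explicitly listed rationals, with a common denominator of polynomial length. The inequalities for these sums and products follow by induction on the number of terms. The invariants of the two loops are the potential and size bounds above, which are polynomial-time predicates. The output circuit consists of copies of $C$, tables and standard circuits for integer arithmetic. So the correctness proof uses only polynomial-time induction, and it is a proof in $\mathsf{PV}_1$.

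Apply Cook's translation. Substitute the actual data and prove the hypotheses by evaluation, leaving $C$ free. EF now proves that if $C$ violates $\mathrm{avg}(g,t)$, then the algorithm outputs a circuit of size at most $s$ computing $h$. Substituting this output into $\mathrm{tt}(h,s)$ derives $\mathrm{avg}(g,t)$. ∎

**Proposition 12.** *Let $\varphi$ have a certificate of size $S$, or let it be a tautology as in Proposition 10. For every $h$ with $\ell\ge 1$ inputs and every $s\ge(S+\ell)^c$, the system $\mathrm{EF}+\mathrm{tt}(h,s)$ proves $\varphi$ in size $s^{O(\rho^4)}$.*

*Proof.* Let $c_0$ be the constant in Lemma 11, and apply that lemma with $t=\lfloor s^{1/c_0}\rfloor$. The resulting $g$ has $\rho(\ell',t)=O(\rho^2)$. By Proposition 7 or 10, $\mathrm{EF}+\mathrm{avg}(g,t)$ proves $\varphi$ in size $t^{O(\rho^4)}$. Replace each instance of $\mathrm{avg}(g,t)$ by its derivation from Lemma 11. ∎

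## 8. Proofs of the main results

*Proof of Theorem 1.* We prove the contrapositives. In each case, the assumed circuit upper bound gives one of the following for every relevant tautology $\varphi$, with $S=|\varphi|^{O(1)}$:

- in (a), a certificate of size $S$, by Lemma 8;
- in (b), a circuit of size $S$ as in Proposition 10, since tensor isomorphism is in $\mathsf{NP}$ and the graph case reduces to the tensor case;
- in (c) and (d), a shallow certificate of size $S$, by Lemmas 8 and 9.

Choose the least $\ell\ge\ell_0$ for which $s=\lfloor2^{\varepsilon\ell}\rfloor\ge(S+\ell)^c$. Then $s=S^{O(1)}$ and $\rho=O(1)$. Proposition 12 gives polynomial-size $\mathrm{EF}_{\mathbf h}$ proofs in (a) and (b). Proposition 7 gives polynomial-size $\mathrm F_{\mathbf h}$ proofs in (c) and (d). ∎

*Proof of Corollary 2.* Replace each instance of an additional axiom by the corresponding instance of its polynomial-size proof. ∎

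*Proof of Corollary 3.* Assume $\oplus\mathsf P\subseteq\mathsf{P/poly}$, and put $m=\lceil\ell^{5/\delta}\rceil$. By Lemma 8, all tautologies of size at most $m$ have certificates of size $S=\ell^{O(1)}$. Fix $k$ such that $\ell^k\ge(S+\ell)^c$ for all large $\ell$.

Suppose $s\ge\ell^k$ and $\mathrm{tt}(h,s)$ has an EF proof of size $2^{\ell^2}$. Then $\log s\le\ell^2$, and so $\rho^4\log s\le\ell^4$. By Proposition 12 and substitution, every tautology of size at most $m$ has an EF proof of size $2^{O(\ell^4)}$. For large $\ell$ this is less than $2^{m^\delta}$, a contradiction. ∎
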